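\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Square summable perturbations of dispersive equations]
{Absolutely continuous spectrum for dispersive equations with square
summable perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a square summable potential does not change the
absolutely continuous part of a one-dimensional Hamiltonian with a
general, possibly nonlocal, dispersion relation. This follows from an
extension of the Kato--Rosenblum theorem to Hilbert--Schmidt
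perturbations whose kernels decay away from the diagonal. For the
discrete Laplacian, we find exactly how much decay is needed.
\end{abstract}
\vspace{1cm}

Let
\[
H=H_0+V,\qquad H_0=h(D),\qquad D=-i\partial_x,
\]
where $x$ runs over $\R$ or $\Z$ and $h$ is the dispersion relation.
The main example of $V$ is a real potential $q\in L^2$, but integral
operators are allowed too. We will show that $H$ and $H_0$ have
unitarily equivalent absolutely continuous (a.c.) parts.

For trace class $V$ this is the Kato--Rosenblum theorem, and for
general Hilbert--Schmidt $V$ it is false by the Weyl--von Neumann
theorem \cite[Chapter X]{kato}. When $h(\xi)=\xi^2$, Deift and Killip
\cite{dk} proved it for $q\in L^2$, after the results of
\cite{ck1,rem} on power decay. No $L^p$ with $p>2$ will do
\cite{kls}. Their theorem was extended to periodic backgrounds
\cite{kil} and to Jacobi and block Jacobi matrices \cite{ks,dks}. The
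long-time evolution was studied in \cite{ck2,den1,den2,dy}. In
particular, Denisov \cite{den2} constructed time-averaged modified
wave operators when $q\ln(2+x)\in L^2(\R^+)$ and suggested other
dispersive equations as a further application.

These works rest on a differential or difference equation for the
generalized eigenfunctions. There is no such equation for fractional
powers $|D|^\alpha$, for $\sqrt{1+D^2}$, or for a matrix with
infinitely many diagonals. For these operators we know of no earlier
proof that any a.c. spectrum survives a general $L^2$ perturbation.
The argument below uses only the resolvent. It gives the exact
multiplicity and locates the borderline between the theorems of
Deift--Killip and Weyl--von Neumann.\bigskip

First, some notation. The norms in the trace class $\Sch_1$ and the
Hilbert--Schmidt class $\Sch_2$ are $\|\cdot\|_1$ and $\|\cdot\|_2$.
The multiplicity of the a.c. spectrum of $H$ at $E$ is $m_H(E)$. To
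include systems and periodic operators, we let functions take values
in a separable Hilbert space $\mathcal K$, and $h(\xi)$ is then a
self-adjoint operator in $\mathcal K$. We work on the Fourier side.
There, $H_0$ is multiplication by $h(\xi)$, with $\xi\in\R$ or
$\xi\in\R/2\pi\Z$, and
\[
T_s=e^{-isx}\quad\text{is the shift}\quad f(\xi)\mapsto f(\xi+s).
\]

A bounded open interval $I$ will be called \emph{regular with $m$
channels} if there are bounded open intervals (or arcs)
$\Xi_1,\dots,\Xi_m$, $C^2$ diffeomorphisms $h_j:\Xi_j\to I$, and $C^1$
functions $u_j:\Xi_j\to\mathcal K$ with the following property: the
map
\[
\mathcal U(f_1,\dots,f_m)=\sum_j f_ju_j
\]
is unitary from $\bigoplus_jL^2(\Xi_j)$ onto the range of
$Q=\one_I(H_0)$, and it carries multiplication by $\diag(h_j)$ to
$H_0$. In this case $m_{H_0}=m$ on $I$.

One elementary fact about analytic functions will be used twice.

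\begin{lemma}\label{rect}
Let $f$ be analytic near the rectangle $|\re w|\le\rho$,
$\eta_0\le\im w\le\eta_0+\rho$, and let
\[
\frac1\rho\int_{-\rho}^{\rho}|f(s+i\eta)-f(i\eta)|\,ds\le\varepsilon,
\qquad \eta_0\le\eta\le\eta_0+\rho .
\]
Then $|f(i\eta_0+i\rho)-f(i\eta_0)|\le3\varepsilon$. The same holds for
matrix-valued $f$.
\end{lemma}
\begin{proof}
Take $\rho=1$ and put $F(\eta)=\int_{-1}^1(1-|s|)f(s+i\eta)ds$. Then
$|F(\eta)-f(i\eta)|\le\varepsilon$. Integration by parts gives
$F'(\eta)=i\int_{-1}^1\sgn(s)(f(s+i\eta)-f(i\eta))ds$, so
$|F'|\le\varepsilon$.
\end{proof}

Our main result is

\begin{theorem}\label{main}
Let $I$ be regular with $m$ channels. Let $V$ be symmetric and
$H_0$-compact, and suppose that
\begin{equation}\label{cond}
VQ\in\Sch_2,\qquad
\int_0^1\|Q[T_s,V]Q\|_2\,\frac{ds}{s^{3/2}}<\infty .
\end{equation}
Then $m_H(E)=m$ for a.e. $E\in I$.
\end{theorem}

Here $Q[T_s,V]Q$ stands for $QT_s(VQ)-(VQ)^*T_sQ$. It vanishes if $V$
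is a potential, which leads to the first consequence.

\begin{theorem}\label{pot}
Let $h$ be real, continuous, and $C^2$ outside a finite set. Let
$q\in L^2$ be real. On the line, assume also that $|h(\xi)|\to\infty$
as $|\xi|\to\infty$, and that $(1+h^2)^{-1}\in L^1$ or
$q\in L^\infty$. Then the a.c. parts of $h(D)+q$ and $h(D)$ are
unitarily equivalent.
\end{theorem}

This covers $|D|^\alpha$ with $\alpha>1/2$ (every $\alpha>0$ if $q$ is
bounded), $\sqrt{1+D^2}$, all nonconstant real polynomials in $D$, and
lattice operators with hopping $|n-k|^{-a}$, $a>1$. The second
consequence shows that \eqref{cond} is sharp.

\begin{theorem}\label{sharp}
Let $(H_0f)_n=f_{n+1}+f_{n-1}$ in $\ell^2(\Z)$. For a positive
nondecreasing sequence $\sigma(0),\sigma(1),\dots$ and a Hermitian
matrix $V$, put
\[
\|V\|_\sigma^2=\sum_{n,k}\sigma(|n-k|)\,|V_{nk}|^2 .
\]
\begin{itemize}
\item[(a)] If $\sum1/\sigma(n)<\infty$ and $\|V\|_\sigma<\infty$, then
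the a.c. part of $H_0+V$ is unitarily equivalent to $H_0$.
\item[(b)] If $\sum1/\sigma(n)=\infty$, there are $V$ with arbitrarily
small $\|V\|_\sigma$ such that $H_0+V$ has an orthonormal basis of
finitely supported eigenvectors.
\end{itemize}
\end{theorem}

The plan is as follows. We build from the resolvent a nonnegative
function $e(z)$ that measures backscattering. It takes the place of
the logarithm of the inverse transmission coefficient, whose
harmonicity underlies \cite{dk}. Our $e$ is not harmonic. However, a
complex boost in the spirit of Combes and Thomas \cite{ct} shows that
$\Delta e$ is small as long as $e$ is small. We close this circle on a
sawtooth domain, as in Carleson's proof of the local Fatou theorem
\cite{car}.\bigskip

Until the proof of Theorem \ref{main}, we deal with a model operator
$H=h+V$ in $L^2(\R;\C^m)$. Here $h=\diag(h_1,\dots,h_m)$ is
multiplication by a real $C^2$ function, and $v=h'$, $v^{-1}$, $v'$
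are bounded. The operator $V$ is self-adjoint and
\[
\|V\|_*=\|V\|_2+\int_0^1\|[T_s,V]\|_2\,\frac{ds}{s^{3/2}}<\infty .
\]
Implicit constants depend only on $h$ unless stated otherwise. The
matrix $J=\sgn v$ is constant, and $P=(1+J)/2$ projects onto the waves
that move to the right. For $z=E+iy$, $y>0$, put
\[
G(z)=(H-z)^{-1},\qquad
\beta(z)=y\|[P,G(z)]\|_2=y\|G(z)[P,V]G(z)\|_2 .
\]
The last expression gives
\begin{equation}\label{b1}
\beta(z)\le2\|VG(z)\|_2\le2\|V\|_2/y
\end{equation}
and, since $\|(H-z')G(z)\|\le1+|z-z'|/y$,
\begin{equation}\label{b2}
\beta(z)\le8\beta(z')\quad\text{if}\quad|z-z'|\le y,\quad\im z'\ge y/2 .
\end{equation}

When $\beta$ is small, one may damp the waves moving in one direction
and amplify the others without losing invertibility.

\begin{lemma}\label{inv}
Let $M\ge1$, $z=E+i\rho$, and $\beta(z)\le\delta=(4M(M+1)^2)^{-1}$.
Suppose that $N$ commutes with $P$ and
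\begin{equation}\label{N}
\|N\|\le M\rho,\qquad J\im N\ge\rho/M .
\end{equation}
Then $R=(H-E+N)^{-1}$ exists and, with constants depending on $M$,
\[
\rho\|R\|+\|(H-z)R\|+\|R(H-z)\|\lesssim1,\qquad
\rho\|[P,R]\|_2\lesssim\beta(z).
\]
\end{lemma}
\begin{proof}
Let $L=H-E+N$. For $\psi$ in the domain of $H$,
\[
|\im\langle H\psi,J\psi\rangle|=|\langle[P,V]\psi,\psi\rangle|
\le\frac{\beta(z)}\rho\|(H-z)\psi\|^2
\le\frac{2\delta}\rho\bigl(\|L\psi\|^2+(M+1)^2\rho^2\|\psi\|^2\bigr).
\]
Taking the imaginary part of $\langle L\psi,J\psi\rangle$, we get
\[
\frac\rho{2M}\|\psi\|^2\le\|L\psi\|\|\psi\|+\rho^{-1}\|L\psi\|^2 .
\]
So $\rho\|\psi\|\lesssim\|L\psi\|$. The same holds for $L^*$, and hence
$\rho\|R\|\lesssim1$. The other bounds follow from $H-z=L-(N+i\rho)$
and
\[
[P,R]=-R(H-z)\cdot G(z)[P,V]G(z)\cdot(H-z)R .\qedhere
\]
\end{proof}

Let $H_+=PHP$ and $H_-=P^\perp HP^\perp$ act in the ranges of $P$ and
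$P^\perp$. Denote their resolvents by $G_\pm$ and put $B=PVP^\perp$.
Define
\[
\mathcal D(z_1,z_2)=\det\bigl(1-BG_-(z_2)B^*G_+(z_1)\bigr),\qquad
e(z)=2\ln\left|\frac{\mathcal D(z,z)}{\mathcal D(\bar z,z)}\right|.
\]
The determinant is analytic in non-real $z_1,z_2$. It is nonzero
exactly when $H-z_1P-z_2P^\perp$ is invertible.

\begin{lemma}\label{ent}
If $\beta(z)<1/4$, then $2\beta(z)^2\le e(z)\le6\beta(z)^2$ and
\[
\Delta e(z)=-4\re\tr\bigl([P,R]^2\bigr),\qquad R=(H-E+iyJ)^{-1}.
\]
\end{lemma}
\begin{proof}
The operator $S=1+2iyG(z)$ is unitary. With
$\Sigma=BG_-(z)B^*\in\Sch_1$, the Schur complement formula gives
$PG(z)P=(H_+-z-\Sigma)^{-1}$. Therefore
\[
PSP=(1-\Sigma G_+(\bar z))\cdot(H_+-\bar z)G_+(z)\cdot
(1-\Sigma G_+(z))^{-1},
\]
and the middle factor is unitary. Taking the determinant of
$(PSP)^*PSP$, we obtain
\[
e(z)=-\ln\det\bigl(1-4y^2|P^\perp G(z)P|^2\bigr).
\]
Since $\mathcal D(z,\bar z)=\overline{\mathcal D(\bar z,z)}$, the same
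formula holds with $P$ and $P^\perp$ interchanged. The two formulas
imply the bounds on $e$.

Now let $R=(H-z_1P-z_2P^\perp)^{-1}$ and $R_+=PRP$. We have
\[
PRP^\perp=-R_+BG_-(z_2),\qquad P^\perp RP=-G_-(z_2)B^*R_+,\qquad
\partial_{z_1}R_+=R_+^2,
\]
and $\partial_{z_2}\ln\mathcal D=-\tr(R_+BG_-(z_2)^2B^*)$. So
\[
\partial_{z_1}\partial_{z_2}\ln\mathcal D
=-\tr(PRP^\perp RP)=\tfrac12\tr\bigl([P,R]^2\bigr).
\]
It remains to put $z_1=\bar z$, $z_2=z$, and to note that
$\ln|\mathcal D(z,z)|$ is harmonic.
\end{proof}

Next, we introduce the boost. For $0<y\le\rho$, consider the rectangle
\[
\mathcal R_\rho=\{w:\ |\re w|\le\rho,\ \ \rho-y\le\im w\le2\rho-y\}.
\]
Fix $M$, depending only on $h$, so that $N=iyJ+wv$ satisfies \eqref{N}
for $w\in\mathcal R_\rho$. This fixes $\delta<1/4$. Call $z=E+iy$
\emph{good} if $\beta(E+i\rho)\le\delta$ for all $\rho\ge y$. For good
$z$, the operator
\[
R(w)=(H-E+iyJ+wv)^{-1}
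\]
is analytic near each $\mathcal R_\rho$, $\rho\ge y$, and obeys there
the bounds of Lemma \ref{inv} for the point $E+i\rho$. The rectangles
with $\rho=y,2y,4y,\dots$ are stacked on top of each other, starting
from $w=0$.

A real change of $w$ is almost a conjugation by $T_s$. Indeed, for
$w=s+i\eta\in\mathcal R_\rho$, the resolvent identity gives
\begin{equation}\label{shift}
R(w)T_s-T_sR(i\eta)=R(w)\bigl([T_s,V]+N_sT_s\bigr)R(i\eta),
\end{equation}
where
\[
N_s=h(\xi+s)-h(\xi)-sv(\xi)+i\eta\,(v(\xi+s)-v(\xi)).
\]
The operator $N_sT_s$ commutes with $P$, and $\|N_s\|\lesssim\rho^2$.
To estimate the right side of \eqref{shift}, put
$\Lambda=|H-E-i\rho|^{1/3}$ and
\[
\omega(E,\rho)=\rho\|VG(E+i\rho)\|_2+
\rho^{-4/3}\int_{-\rho}^\rho\|\Lambda^{-1}[T_s,V]\Lambda^{-1}\|_2\,ds .
\]
Left and right multiplications by $H$ commute in $\Sch_2$. The
spectral theorem for this pair and the Cauchy--Schwarz inequality show
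that, for $Y\in\Sch_2$,
\[
\int_\R\|YG(E+i\rho)\|_2^2\,dE=\frac\pi\rho\|Y\|_2^2,\qquad
\int_\R\|\Lambda^{-1}Y\Lambda^{-1}\|_2^2\,dE
\le\|Y\|_2^2\int_\R\frac{dE}{|E+i\rho|^{4/3}} .
\]
Hence
$\|\omega(\cdot,\rho)\|_{L^2}\lesssim\rho^{1/2}\|V\|_2+
\rho^{-3/2}\int_0^\rho\|[T_s,V]\|_2\,ds$, and
\begin{equation}\label{om}
\int_0^1\|\omega(\cdot,\rho)\|_{L^2}\frac{d\rho}\rho+
\sum_{k\ge0}\|\omega(\cdot,2^{-k})\|_{L^2}\lesssim\|V\|_* .
\end{equation}

\begin{lemma}\label{lap}
Let $z=E+iy$ be good. If $y\ge1$, then
$|\Delta e(z)|\lesssim\|V\|_2^2\,y^{-4}$. If $y\le1$, then
\[
|\Delta e(z)|\lesssim\sum_{k\ge0:\ 2^ky\le1}(2^ky)^{-2}\,\omega(E,2^ky).
\]
\end{lemma}
\begin{proof}
Let $g(w)=\tr([P,R(w)]^2)$, so that $\Delta e(z)=-4\re g(0)$. By Lemma
\ref{inv},
\begin{equation}\label{g}
|g(w)|\lesssim\rho^{-2}\beta(E+i\rho)^2,\qquad w\in\mathcal R_\rho .
\end{equation}
Together with \eqref{b1}, this settles the case $y\ge1$.

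On $\mathcal R_\rho$ we have
$\|R\Lambda\|+\|\Lambda R\|\lesssim\rho^{-2/3}$. Commute \eqref{shift}
with $P$. In the term containing $N_s$, the commutator falls on one of
the two factors $R$. Thus
\[
\bigl\|[P,R(w)]-T_s[P,R(i\eta)]T_s^*\bigr\|_2\lesssim
\rho^{-4/3}\|\Lambda^{-1}[T_s,V]\Lambda^{-1}\|_2+\beta(E+i\rho).
\]
Conjugation by $T_s$ does not change the trace, and
$\|[P,R]\|_2\lesssim1/\rho$. Using \eqref{b1}, we get
\[
\frac1\rho\int_{-\rho}^\rho|g(s+i\eta)-g(i\eta)|\,ds
\lesssim\rho^{-2}\omega(E,\rho).
\]
Apply Lemma \ref{rect} to the rectangles with $\rho=y,2y,\dots$, and
stop at the bottom of the one with $\rho\in(1/2,1]$. There,
$|g|\lesssim\omega(E,\rho)$ by \eqref{g} and \eqref{b1}.
\end{proof}

\begin{lemma}\label{stop}
For every bounded interval $\mathcal I$,
\[
\bigl|\{E\in\mathcal I:\ \sup_{y>0}\beta(E+iy)>\delta\}\bigr|\to0
\quad\text{as}\quad\|V\|_*\to0 .
\]
\end{lemma}
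\begin{proof}
Assume $\|V\|_*\le\delta/2$. By \eqref{b1}, the set
$\mathcal B=\{z:\beta(z)\ge\delta\}$ lies in the strip $y\le1$. Define
\[
\gamma(E)=\sup_{z\in\mathcal B}\,(\im z-|E-\re z|)_+,\qquad
\Omega=\{E+iy:\ y>\gamma(E)\},
\]
with $\gamma=0$ if $\mathcal B$ is empty. Then $\gamma$ is
$1$-Lipschitz, $0\le\gamma\le1$, and all points of $\Omega$ are good.
We need to show that $|\mathcal I\cap\{\gamma>0\}|$ is small.

Let $U$ be the Green potential of $|\Delta e|\one_\Omega$ in $\C^+$.
The Green function with pole at $3i$ is $O(y/(1+E^2))$ for $y\le1$,
and its integral over any horizontal line is bounded. By Lemma
\ref{lap} and \eqref{om},
\[
U(3i)\lesssim\|V\|_2^2+\sum_{k\ge0}4^{-k}\int_0^{2^{-k}}
\|\omega(\cdot,2^ky)\|_{L^2}\frac{dy}y\lesssim\|V\|_* .
\]
Also, $e(3i)\lesssim\|V\|_2^2$. The function $e+U$ is superharmonic in
$\Omega$, and $e+U\ge2\beta^2$ there. Consider the open set
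\[
\Gamma=\{E:\ \gamma(E)>0,\ \ \beta(E+i\gamma(E))>\delta/9\}.
\]
By the minimum principle, the part of $\partial\Omega$ above $\Gamma$
has harmonic measure $O(\|V\|_*)$ at $3i$.

Harmonic measure and arclength on a Lipschitz graph are
$A_\infty$-equivalent, with constants depending only on the Lipschitz
constant (Lavrentiev's theorem; see \cite[Chapter VII]{gm} or
\cite{dah}). In our situation, this says that a subset of the graph
above $[-a,a]$ with harmonic measure $t$ at $3i$ has length at most
$C_at^\theta$, where $\theta>0$ is absolute. So
$|\Gamma\cap[-a,a]|\to0$ for every $a$.

Finally, let $\gamma(E)>0$. The supremum in the definition is attained
at some $E_1+iy_1\in\mathcal B$, and $|E-E_1|<y_1\le1$. The Lipschitz
bound gives $\gamma(E_1)\le\gamma(E)+|E-E_1|=y_1$, so
$\gamma(E_1)=y_1$. By \eqref{b2}, the interval
$(E_1-y_1/2,E_1+y_1/2)$ is contained in $\Gamma$. Since $E$ belongs to
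the double of this interval, the Vitali covering lemma yields
$|\mathcal I\cap\{\gamma>0\}|\lesssim|\Gamma\cap[-a,a]|$ with $a$
depending only on $\mathcal I$.
\end{proof}

The second use of the boost turns the absence of backscattering into
a.c. spectrum.

\begin{lemma}\label{low}
For every bounded interval $\mathcal I$,
\[
|\{E\in\mathcal I:\ m_H(E)<m\}|\to0\quad\text{as}\quad\|V\|_*\to0 .
\]
\end{lemma}
\begin{proof}
Define $\Phi:\C^m\to L^2(\R;\C^m)$ by $\Phi a=e^{-\xi^2}a$, and let
$\mu(A)=\tr(\Phi^*\one_A(H)\Phi)$. The total mass of $\mu$ does not
depend on $V$. Take $K\ge1$ and a small dyadic number $\rho_0$, and
consider those $E\in\mathcal I$ for which
\begin{equation}\label{E}
\sup_{y>0}\beta(E+iy)\le\delta,\qquad
\sup_{r>0}\frac{\mu((E-r,E+r))}r\le K,\qquad
\sum_{k\ge0}\omega(E,2^{-k})\le\rho_0^{1/2}.
\end{equation}
By Lemma \ref{stop}, the Hardy--Littlewood inequality, and \eqref{om},
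the remaining $E\in\mathcal I$ form a set of measure $O(1/K)+o(1)$ as
$\|V\|_*\to0$.

Fix $E$ satisfying \eqref{E} and a dyadic $y<\rho_0$. For
$G=G(E+i\rho)$, the second condition in \eqref{E} gives
$\|G\Phi\|^2\lesssim K/\rho$ and
$\|\Lambda G\Phi\|^2\lesssim K\rho^{-1/3}$. On $\mathcal R_\rho$ we
have
\[
R=R(H-E-i\rho)\cdot G,\qquad R=G-G(N+i\rho)R .
\]
Consequently,
\begin{equation}\label{RP}
\|R\Phi a\|\lesssim\|G\Phi a\|,\qquad
\|R\Phi\|^2\lesssim K/\rho,\qquad
\|\Lambda R\Phi\|^2\lesssim K\rho^{-1/3},
\end{equation}
and the same is true for $R^*$. Let $f(w)=\Phi^*R(w)\Phi$. Multiply
\eqref{shift} by $\Phi^*$ on the left and by $\Phi$ on the right. Since
$\|(T_s-1)\Phi\|\lesssim|s|$, we get for $\rho\le1$
\[
\frac1\rho\int_{-\rho}^\rho\|f(s+i\eta)-f(i\eta)\|\,ds
\lesssim K\bigl(\omega(E,\rho)+\rho^{1/2}\bigr).
\]
Lemma \ref{rect}, applied with $\rho=y,2y,\dots,\rho_0/2$, shows that
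$\|f(0)-f(w_0)\|\lesssim K\rho_0^{1/2}$, where $w_0=i(\rho_0-y)$.

Let $f_0$ be the value of $f(w_0)$ for $V=0$. By the resolvent
identity, $\|f(w_0)-f_0\|\lesssim\|V\|_2\rho_0^{-2}$. The matrix
$\im f_0$ is diagonal, and its entries have absolute values
\[
\int_\R\frac{n_j(\xi)\,e^{-2\xi^2}}{(h_j(\xi)-E)^2+n_j(\xi)^2}\,d\xi,
\qquad n_j=y+(\rho_0-y)|h_j'| .
\]
As $n_j$ is comparable to $\rho_0$, these are at least some $c>0$ that
depends only on $h$ and $\mathcal I$. Given $K$, choose $\rho_0$ small
and then $\|V\|_*$ small. We obtain
\[
|(\im f(0))a|\ge c|a|/2,\qquad a\in\C^m,
\]
for all dyadic $y<\rho_0$.

On the other hand, $\im f(0)=-y\,\Phi^*R(0)^*JR(0)\Phi$. By \eqref{RP}
with $\rho=y$,
\[
c|a|\lesssim\sqrt{Ky}\,\|G(E+iy)\Phi a\|,\quad\text{that is,}\quad
\im\bigl(\Phi^*G(E+iy)\Phi\bigr)\gtrsim c^2/K .
\]
For a.e. $E$, the last matrix converges, as $y\to0$, to $\pi$ times
the density of the measure $\Phi^*\one_A(H)\Phi$. The rank of this
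density does not exceed $m_H(E)$. So $m_H(E)\ge m$ for a.e. $E$
satisfying \eqref{E}, and $K$ was arbitrary.
\end{proof}

We can now remove the smallness and compute the multiplicity. The
upper bound in the next proof uses one half of Voiculescu's formula for
the quasicentral modulus \cite{voi}, with its short proof included.

\begin{lemma}\label{model}
Let $I'$ be a compact interval and $Q'=\one_{I'}(h)$. If $V=Q'VQ'$ and
$\|V\|_*<\infty$, then $m_H=m$ a.e. on $I'$.
\end{lemma}
\begin{proof}
Let $X=i\partial_\xi$ and $\Pi_n=\one_{[-n,n]}(X)$. Then
$\|\Pi_nQ'\|_2^2\le Cn$, so $\Pi_nV\Pi_n\in\Sch_1$. (In this proof,
constants may depend on $I'$.) Since $\Pi_n$ commutes with $T_s$,
dominated convergence gives $\|V-\Pi_nV\Pi_n\|_*\to0$. By the
Kato--Rosenblum theorem, $H$ and $H-\Pi_nV\Pi_n$ have the same
multiplicity function. Lemma \ref{low} shows that $m_H\ge m$ a.e.

The range of $Q'$ reduces $H$. If $H'$ is the restriction of $H$ to it,
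then $m_{H'}=m_H$ a.e. on $I'$. So it suffices to prove
\begin{equation}\label{up}
\int_\R m_{H'}(E)\,dE\le m|I'| .
\end{equation}
Realize the a.c. part of $H'$ as multiplication by $E$ in
$\bigoplus_kL^2(A_k)$, where $A_k=\{m_{H'}\ge k\}$. Let $\psi_k$ be the
function $1$ in the $k$-th summand, and put
$\psi_k(t)=e^{-itH'}\psi_k$. If $F\ge0$ is trace class, then
$\langle F\psi_k(t),\psi_k(t)\rangle\to0$ as $t\to\pm\infty$.
Therefore
\begin{equation}\label{flux}
2\sum_k\langle F\psi_k,\psi_k\rangle\le
\sum_k\int_\R\bigl\langle\,|[H',F]|\,\psi_k(t),\psi_k(t)\bigr\rangle\,dt
\le2\pi\|[H',F]\|_1 .
\end{equation}
The last step is Plancherel's theorem applied to each eigenvector of
$|[H',F]|$.

Choose $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$,
$\theta(0)=1$, and $\int|\theta'|=2$. Put
\[
\theta_n=\theta(X/n),\qquad\theta_n'=n^{-1}\theta'(X/n),\qquad
F_n=Q'\theta_nQ' .
\]
Let $\tilde h\in C_c^2$ and $b\in C_c^1$ be real diagonal functions
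that coincide with $h$ and $|v|^{1/2}$ on the support of $Q'$. Each of
the operators
\[
Z_1=[V,\theta_n],\qquad Z_2=[\tilde h,\theta_n]+i\tilde h'\theta_n',
\qquad Z_3=[b,\theta_n']
\]
satisfies $\Pi_n^\perp Z\Pi_n^\perp=0$, and hence
$\|Q'ZQ'\|_1\le C\sqrt n\,\|Z\|_2$.

The kernel of $\theta_n$ is $nk(n(\xi-\xi'))$ with a Schwartz function
$k$, so Taylor's formula gives $\|Z_2\|_2+\|Z_3\|_2=O(n^{-3/2})$. The
function $\kappa(s)=\|[T_s,V]\|_2$ is even, bounded, and subadditive.
Thus $\kappa(s)\le2s^{-1}\int_0^s\kappa=o(s^{1/2})$ as $s\to+0$.
Writing $\theta_n$ as a Fourier integral of the shifts $T_{s/n}$, we
get $\|Z_1\|_2=o(n^{-1/2})$. So
$[H',F_n]=-iJQ'b\,\theta_n'\,bQ'+o(1)$ in $\Sch_1$, and
\[
\|[H',F_n]\|_1\le\frac1{2\pi}\int|\theta'|\cdot
\sum_j\int_{h_j^{-1}(I')}|h_j'|\,d\xi+o(1)=\frac{m|I'|}\pi+o(1).
\]
Since $F_n\to Q'$ strongly, \eqref{flux} and Fatou's lemma give
\eqref{up}.
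\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $m=0$, the claim follows from Weyl's theorem on the essential
spectrum. Let $m\ge1$ and take intervals
$I_0\Subset I_1\Subset I'\Subset I$, where $I_0=(E_0-r,E_0+r)$, $I_1$
is open, and $I'$ is compact. Choose a real $\chi\in C_c^\infty(I')$
equal to $1$ on $I_1$, and write $\chi$ also for $\chi(H_0)$. Put
\[
\widetilde H=H_0+\chi V\chi,\qquad\Pi=\one_{I_0}(H),\qquad
\widetilde\Pi=\one_{I_0}(\widetilde H).
\]
We first show that $m_H=m_{\widetilde H}$ a.e. on $I_0$.

Let $Q_1=\one_{I_1}(H_0)$, $Y=Q_1^\perp\Pi$, and let $A$ be the
compression of $H$ to the range of $Q_1^\perp$. Then
\[
(A-E_0)Y=Y(H-E_0)\Pi-Q_1^\perp VQ_1\Pi ,
\]
and the last term is in $\Sch_2$. By Weyl's theorem, $A$ has no
essential spectrum in $I_1$. So, for some $r'>r$, the projection
$F=\one_{[E_0-r',E_0+r']}(A)$ has finite rank. Apply
$(A-E_0)^{-1}F^\perp$ to the equation and iterate. We get a series for
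$F^\perp Y$ that converges in $\Sch_2$ with ratio $r/r'$. Thus
$Y\in\Sch_2$, and so $(1-\chi)\Pi\in\Sch_2$. In the same way,
$(1-\chi)\widetilde\Pi\in\Sch_2$. Also, $\widetilde\Pi=Q\widetilde\Pi$,
because $Q$ reduces $\widetilde H$ and $\widetilde H=H_0$ on the range
of $Q^\perp$. It follows that
\[
\Pi(H-\widetilde H)\widetilde\Pi=\Pi(1-\chi)\cdot VQ\widetilde\Pi+
(V\chi\Pi)^*\cdot(1-\chi)\widetilde\Pi\in\Sch_1 .
\]

Pearson's theorem \cite[Theorem XI.7]{rs} states that
$e^{itH}\mathcal Je^{-it\widetilde H}$ converges strongly on the a.c.
subspace of $\widetilde H$ if $\mathcal J$ is bounded and
$H\mathcal J-\mathcal J\widetilde H\in\Sch_1$. We apply it to
$\mathcal J=\Pi\widetilde\Pi$. For $f\in C_c(I_0)$, the operator
$\Pi^\perp f(\widetilde H)=\Pi^\perp(f(\widetilde H)-f(H))$ is compact,
so the factor $\Pi$ can be dropped in the limit. Hence the usual wave
operator exists on the a.c. part of the range of $\widetilde\Pi$. The
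roles of $H$ and $\widetilde H$ can be reversed, and so their a.c.
parts over $I_0$ are unitarily equivalent.

It remains to identify $\widetilde H$ with a model operator. Extend
each $h_j$ from $h_j^{-1}(I')$ to a $C^2$ function on $\R$ whose
derivative does not vanish and is constant near $\pm\infty$. For
$f\in L^2(\R;\C^m)$, put
\[
\mathcal U_\chi f=\sum_jf_j\cdot(\chi\circ h_j)\,u_j,\qquad
W=\mathcal U_\chi^*V\mathcal U_\chi .
\]
Then $W=Q'WQ'\in\Sch_2$, and the parts of $\widetilde H$ and
$\diag(h_j)+W$ over $I'$ are unitarily equivalent. The coefficients of
$\mathcal U_\chi$ are $C^1$ and compactly supported, so
$\|T_s\mathcal U_\chi-\mathcal U_\chi T_s\|\le C|s|$. Therefore
\[
\|[T_s,W]\|_2\le C\bigl(\|Q[T_s,V]Q\|_2+|s|\,\|VQ\|_2\bigr),
\]
and $\|W\|_*<\infty$ by \eqref{cond}. Lemma \ref{model} gives $m_H=m$
a.e. on $I_0$, and $I_0\Subset I$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
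The values of $h$ at its critical points and at the finitely many
exceptional points form a closed set, which has measure zero by Sard's
lemma. Every other $E\in\R$ has finitely many preimages and lies in a
regular interval, with $u_j=1$. Since $qf(D)\in\Sch_2$ for $f\in L^2$,
we have $qQ\in\Sch_2$. The operator $q(H_0+i)^{-1}$ is either
Hilbert--Schmidt or, for bounded $q$, a norm limit of Hilbert--Schmidt
operators. Finally, $Q[T_s,q]Q=0$. Theorem \ref{main} gives
$m_H=m_{H_0}$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) Let $V_j$ be the part of $V$ with $2^j\le|n-k|<2^{j+1}$. Then
$\|[T_s,V]\|_2\le\sum_j\min(2,2^{j+1}|s|)\|V_j\|_2$, and so
\[
\int_0^1\|[T_s,V]\|_2\frac{ds}{s^{3/2}}\lesssim\sum_j2^{j/2}\|V_j\|_2
\le\Bigl(\sum_j\frac{2^j}{\sigma(2^j)}\Bigr)^{1/2}\|V\|_\sigma<\infty .
\]
Every $E\ne\pm2$ lies in a regular interval, and Theorem \ref{main}
applies.

(b) As in the proof of the Weyl--von Neumann theorem, we will decouple
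$H_0$ into finite blocks. Let $\delta_n$ be the standard basis. Take
angles with $\theta_1=\pi/4$ and $\theta_n=0$ for $n\ge N$, and define
another orthonormal basis by
\[
f_n=\cos\theta_n\,\delta_n+\sin\theta_n\,\delta_{1-n},\qquad
g_n=-\sin\theta_n\,\delta_n+\cos\theta_n\,\delta_{1-n},\qquad n\ge1 .
\]
Let $\Pi$ project onto the span of the $f_n$, and put
$W=-\Pi H_0\Pi^\perp-\Pi^\perp H_0\Pi$. Then $H_0+W$ commutes with
$\Pi$. We have $\langle H_0f_1,g_1\rangle=\cos2\theta_1=0$, and the
only nonzero numbers among $\langle H_0f_n,g_k\rangle$ are
$\sin(\theta_n-\theta_k)$ with $k=n\pm1$. The sites in $\{n,1-n\}$ and
$\{n+1,-n\}$ are at most $2n$ apart. Choosing $\theta_n-\theta_{n+1}$
proportional to $1/\sigma(2n)$ for $n<N$, we obtain
\[
\|W\|_\sigma^2\le4\sum_{n<N}\sigma(2n)(\theta_n-\theta_{n+1})^2
=\frac{\pi^2}4\Bigl(\sum_{n<N}\frac1{\sigma(2n)}\Bigr)^{-1}\to0,
\qquad N\to\infty .
\]

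The matrix $W$ lives on $[1-N,N]$. The projection $\Pi$ equals $1$ to
the right of this interval and $0$ to the left. Take translates
$W_j,\Pi_j$, $j\in\Z$, of such pairs, placed on disjoint intervals
ordered from left to right, with $\sum\|W_j\|_\sigma^2$ as small as we
like. For $V=\sum W_j$, the operator $H_0+V$ commutes with every
$\Pi_j$. The differences $\Pi_j-\Pi_{j+1}$ are mutually orthogonal
projections that sum to $1$, and each of them lives on a finite
interval. Diagonalizing $H_0+V$ in their ranges, we get the required
basis.
\end{proof}

Theorem \ref{pot} shows that the scattering states are present with
the free multiplicity. It does not give their phases at large times,
and we have not constructed modified wave operators. It would be
interesting to know whether the averaged asymptotics of \cite{den2}
has an analog for every dispersion relation in that theorem.

\end{document}
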